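\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\mor}{\operatorname{Mor}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}

\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{theorem}{section}
\numberwithin{remark}{section}
\numberwithin{claim}{section}
\numberwithin{corollary}{section}
\numberwithin{definition}{section}

\title{Stable Pulses and Homoclinic Snaking for the Cubic--Quintic Swift--Hohenberg Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

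\begin{document}

\maketitle

\begin{abstract}
We prove that the Swift--Hohenberg equation
$u_t=-(1+\partial_x^2)^2u-\mu u+\nu u^3-u^5$ has infinitely many pulses of Morse index zero, and that its symmetric pulses snake. Let $0<\nu<7.3$ lie outside an exceptional set, which is finite or accumulates only at $0$. Then, for all $\mu$ in an open interval, there are orbitally stable pulses with any sufficiently large number of rolls. If also $\nu\le4/\sqrt3$, curves of even and of odd pulses leave the Turing point, become infinitely wide, and cross a fixed interval of values of $\mu$ infinitely often. The results reach arbitrarily small $\nu$, where these intervals are predicted to be exponentially thin. The proofs use no transversality hypothesis and no numerical computation. As an application, we obtain the pinning of fronts between the zero state and a periodic pattern.
\end{abstract}

\section{Introduction}\label{introduction}

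We consider the Swift--Hohenberg equation
\begin{equation}\label{sh}
u_t=-(1+\partial_x^2)^2u-\mu u+\nu u^3-u^5,\quad x\in\R,
\end{equation}
with $u$ real-valued and $\mu,\nu>0$. This is the $L^2$ gradient flow of the energy $E=E_{\R}$, where for an interval $I$
\begin{equation*}
E_I(u)=\int_I \Big(\frac12(u'')^2-(u')^2+G(u)\Big)dx,\qquad
G(u)=\frac{1+\mu}{2}u^2-\frac{\nu}{4}u^4+\frac16u^6 .
\end{equation*}
Steady states solve
\begin{equation}\label{ode}
u''''+2u''+G'(u)=0,
\end{equation}
and a {\it pulse} is a nonzero solution of (\ref{ode}) in $H^2(\R)$. The linearization about a pulse is governed by the self-adjoint operator
\begin{equation*}
\mathcal{L}=\partial_x^4+2\partial_x^2+G''(u(x)),
\end{equation*}
whose essential spectrum is $[\mu,\infty)$. We write $\mor(\mathcal{L})$ for its Morse index, the number of its negative eigenvalues.

Howard and Sukhtayev \cite{HS} expressed the Morse index of a Sturm--Liouville system on a half-line through a Maslov index and a boundary term, and related formulas for fourth order problems appear in \cite{BJP,CDB}. Such formulas give the index of a wave that is already known. They leave open the question behind them: which equations have localized waves of index zero? For second order gradient systems symmetric pulses are unstable \cite{BCJLMS}. For (\ref{sh}), computations show the opposite behavior \cite{BK,SB}. There appear to be infinitely many stable pulses for all $\mu$ in an interval, lying on curves that wind back and forth across this interval while the pulses add rolls. This is called {\it homoclinic snaking}.

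The mechanism was proposed by Pomeau \cite{Pomeau} and described geometrically in \cite{CRT,WC}. Rigorous treatments of snaking \cite{BKLSW} and of stability along the branches \cite{MS} assume suitably nondegenerate heteroclinic connections between the zero state and a periodic orbit. Hypotheses of this kind have been verified for weakly coupled lattices \cite{BS}, and they can be examined by computer at individual parameter values. For small $\nu$ they concern an effect beyond all orders in $\nu$, which has been calculated by formal exponential asymptotics \cite{CK,DMCK}. To our knowledge, neither snaking nor the existence of stable pulses has been proved for (\ref{sh}) in this regime. We prove both here.

\begin{definition}\label{stable}
Set $d(v,u)=\inf_{y\in\R}\|v-u(\cdot+y)\|_{H^2}$. We call a pulse $u$ stable if $\mor(\mathcal{L})=0$ and there exist $c,\epsilon>0$ and $k\in\mathbb{N}$ such that
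\begin{equation}\label{coercive}
E(v)-E(u)\ge c\,d(v,u)^{2k}\quad\text{whenever } d(v,u)<\epsilon .
\end{equation}
\end{definition}

Solutions of (\ref{sh}) with data in $H^2(\R)$ are continuous in time, persist while they stay bounded, and have nonincreasing energy \cite{Henry}. Hence (\ref{coercive}) implies orbital stability: a solution that starts near $u$ stays near the translates of $u$ for all $t>0$.

To locate the relevant values of $\mu$, we need the energy of a single roll.

\begin{definition}\label{lap}
For $a,b\ge0$ with $a+b>0$, a lap from $-a$ to $b$ is a $C^2$ function $u$ on some interval $[0,T]$ such that $u(0)=-a$, $u(T)=b$, $u'(0)=u'(T)=0$, and $u'>0$ on $(0,T)$. We let $S(a,b)$ be the infimum of $E_{[0,T]}(u)$ over all such laps, with $T$ free. We set $S(0,0)=0$ and $W(a)=S(a,a)$.
\end{definition}

\begin{lemma}\label{maxwell}
There exist $\nu_*>7.3$ and an increasing real analytic function $\mu_M$ on $(0,\nu_*)$, with
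\begin{equation*}
\frac{27}{160}\nu^2\le\mu_M(\nu)\le\frac{3}{16}\nu^2,
\end{equation*}
such that for $\mu=\mu_M(\nu)$ the function $W$ is nonnegative and has exactly one positive zero $a_M$.
\end{lemma}

The value $\mu_M(\nu)$ is the {\it Maxwell point}, at which a periodic steady state of amplitude $a_M$ has the same energy as the zero state. Our main results are the following.

\begin{theorem}\label{stable-theorem}
There is a set $\cN\subset(0,\nu_*)$, which is finite (possibly empty) or a sequence decreasing to $0$, with the following property. For every $\nu\in(0,\nu_*)\setminus\cN$ there exist $\delta,\bar a>0$ and $n_0\in\mathbb{N}$ such that, whenever $|\mu-\mu_M(\nu)|<\delta$ and $n\ge n_0$, equation (\ref{sh}) has a stable pulse with exactly $n$ critical points at which $|u|>\bar a$. This pulse is even if $n$ is odd, and odd if $n$ is even.
\end{theorem}

\begin{theorem}\label{snake-theorem}
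Let $0<\nu\le4/\sqrt3$ with $\nu\notin\cN$. There is a continuous curve
\begin{equation*}
\R\ni s\mapsto(\mu(s),u_s)\in(0,\nu^2/4)\times H^2(\R)
\end{equation*}
of uniformly bounded even pulses such that:
\begin{enumerate}[(i)]
\item $\mu(s)\to0$ and $\|u_s\|_{L^\infty}\to0$ as $s\to-\infty$;
\item $\|u_s\|_{L^2}\to\infty$ as $s\to+\infty$;
\item $0<\liminf_{s\to+\infty}\mu(s)<\limsup_{s\to+\infty}\mu(s)$.
\end{enumerate}
There is also a curve of odd pulses with these properties.
\end{theorem}

\begin{remark}
By (iii), each curve crosses a fixed interval of values of $\mu$ infinitely many times. We expect that $\cN$ is empty, but we do not prove this. Nor do we prove that the stable pulses of Theorem \ref{stable-theorem} lie on the curves of Theorem \ref{snake-theorem}. The convexity argument in Section \ref{maxwell-section} uses the form of $G$, and it does not cover the quadratic--cubic equation.
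\end{remark}

The proofs start from the reduction of (\ref{ode}) to a monotone recurrence for the amplitudes of successive extrema. This reduction and the substitution $\rho=(u')^{3/2}$ are taken from van den Berg and Vandervorst \cite{BV}. At the Maxwell point the recurrence satisfies a dichotomy familiar from Aubry--Mather theory \cite{AD,Mather}: either the unstable manifold of $0$ consists entirely of fronts, or there is an energy barrier, which allows stable states to be built by constrained minimization. A related construction for equations with two equal wells appears in \cite{KKV}.

The difficulty is to exclude the first alternative when the barrier is exponentially small. We do this without estimating the barrier, using the classical principle that an analytic function vanishes identically or has isolated zeros. Two new facts make the principle applicable. First, $W(a)/a^2$ is convex in $a^2$, so the Maxwell points form a single analytic curve along which the periodic orbit stays hyperbolic. Second, at the far end of this curve an equilibrium of (\ref{ode}) obstructs the family of fronts.

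\section{ODE Preliminaries}\label{ode-section}

We write
\begin{equation}\label{G-square}
G(u)=u^2\Big[\frac16\Big(u^2-\frac{3\nu}{4}\Big)^2+\gamma\Big],\qquad
\gamma=\frac{1+\mu}{2}-\frac{3\nu^2}{32},
\end{equation}
and we work in the parameter region $\Omega=\{(\mu,\nu):\mu,\nu,\gamma>0\}$ and its closure. Equation (\ref{ode}) has the first integral
\begin{equation*}
H=u'u'''-\frac12(u'')^2+(u')^2+G(u),
\end{equation*}
which vanishes along pulses. At a critical point of a solution with $H=0$ we have $(u'')^2=2G(u)$.

\begin{lemma}\label{lap-lemma}
Let $(\mu,\nu)\in\overline\Omega$ and $h=a+b>0$. The infimum $S(a,b)$ is attained by the unique lap from $-a$ to $b$ that solves (\ref{ode}) with $H=0$. The function $S$ is symmetric in $(a,b)$ and continuous on $[0,\infty)^2\times\overline\Omega$. On bounded subsets of this set, the minimizing laps satisfy
\begin{equation*}
C^{-1}\le T\le C,\qquad \|u\|_{C^3}\le Ch,\qquad |S(a,b)|\le Ch^2 .
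\end{equation*}
\end{lemma}

\begin{proof}
Given a lap, we regard $\rho=(u')^{3/2}$ as a function of $u$. Then $\rho\in H^1_0(-a,b)$, and the energy of the lap equals
\begin{equation*}
J(\rho)=\int_{-a}^b\Big(\frac29\rho_u^2-\rho^{2/3}+G(u)\rho^{-2/3}\Big)du .
\end{equation*}
The direct method gives a minimizer of $J$ among nonnegative functions in $H^1_0$. Passing to the least concave majorant does not increase $J$, so we may take the minimizer to be concave. It is then positive in the interior and satisfies
\begin{equation}\label{rho-ode}
\rho_{uu}=-\frac32\big(\rho^{-1/3}+G(u)\rho^{-5/3}\big).
\end{equation}
The right-hand side increases with $\rho$. By the maximum principle, (\ref{rho-ode}) has only one positive solution that vanishes at both ends.

By concavity $T=\int\rho^{-2/3}du$ is finite, so $u'=\rho(u)^{2/3}$ defines a function on $[0,T]$. Since $\rho_{uu}=\frac32(u')^{-5/2}(u'u'''-\frac12(u'')^2)$, equation (\ref{rho-ode}) is equivalent to $H=0$, and differentiation gives (\ref{ode}). The function $u''''+2u''=-G'(u)$ is bounded, so $u$ is smooth up to the endpoints. This proves the first assertion. Symmetry follows by replacing $u(x)$ with $-u(T-x)$.

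Next we set $u=-a+hy$ and $\rho=h^{3/2}\sigma(y)$. Then
\begin{equation*}
J=h^2\int_0^1\Big(\frac29\sigma_y^2-\sigma^{2/3}+g\sigma^{-2/3}\Big)dy,\qquad g(y)=h^{-2}G(-a+hy),
\end{equation*}
and $g$ is bounded on bounded sets of the parameters. The maximum $M$ of the minimizer $\sigma$ is bounded above by coercivity. It is bounded below because $-\sigma_{yy}\ge\frac32M^{-1/3}$. As $M\min(y,1-y)\le\sigma\le M$, the length $T=\int_0^1\sigma^{-2/3}dy$ is bounded above and below. It follows that $S/h^2$ is bounded and is Lipschitz as a function of $g\in C[0,1]$, which gives the continuity of $S$. Finally, $u$ and $u''''+2u''$ are $O(h)$ on an interval of length comparable to $1$, so $\|u\|_{C^3}\le Ch$.
\end{proof}

Subscripts on $S$ will denote partial derivatives in its two arguments.

\begin{lemma}\label{twist-lemma}
For $(\mu,\nu)\in\Omega$ and $(a,b)\in[0,\infty)^2\setminus\{(0,0)\}$, the function $S$ is real analytic in $(a,b,\mu,\nu)$, and
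\begin{equation*}
S_1=-u'''(0),\qquad S_2=-u'''(T),\qquad S_{12}<0,
\end{equation*}
where $u$ is the minimizing lap. Moreover, $S_1(0,b)<0$ for $b>0$.
\end{lemma}

\begin{proof}
By symmetry we may assume $b>0$. The lap has initial data
\begin{equation*}
(u,u',u'',u''')(0)=(-a,0,\sqrt{2G(a)},j),
\end{equation*}
where $\sqrt{2G(a)}$ extends analytically through $a=0$. If $a=0$, then $j>0$, since $u$ is increasing. At the other end $u''(T)=-\sqrt{2G(b)}<0$. Hence nearby values of $(a,j,\mu,\nu)$ with $a\ge0$ also give laps, whose length and final value depend analytically on these data. The derivative of the final value with respect to $j$ is $y(T)$, where $y=\partial_ju$.

We write $y=\xi u'$ and $\eta=\xi'$. Differentiating $H=0$ in $j$, and using (\ref{ode}) and $H=0$ to simplify, we obtain
\begin{equation*}
\big((u')^2\eta'\big)'=\big(4G(u)+2(u')^2\big)\eta .
\end{equation*}
As $y\sim x^3/6$ near $0$, the function $\xi$ is analytic at $0$, both $\xi$ and $\eta$ are positive for small $x>0$, and $(u')^2\eta'\to0$ as $x\to0$. Thus $(u')^2\eta'$ is positive and increasing on $(0,T)$, and $\xi>0$ there. If $y(T)=0$, then $\xi$ is analytic at $T$ and $(u')^2\eta'\to0$ as $x\to T$, which is impossible. So $y(T)>0$, and the implicit function theorem makes $j$, $T$ and $S$ analytic in $(a,b,\mu,\nu)$.

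The first variation of the energy along this family is
\begin{equation*}
dS=-u'''(0)\,da-u'''(T)\,db+H\,dT,
\end{equation*}
and $H=0$. In particular $S_1=-j$ and $S_{12}=-1/y(T)<0$.
\end{proof}

\begin{remark}\label{general-G}
These two proofs apply to any even polynomial potential for which $G(u)/u^2$ is a polynomial that is positive on $[-a,b]$, and they give analytic dependence on its coefficients.
\end{remark}

For the rest of this section $(\mu,\nu)\in\Omega$. The bounds in Lemma \ref{lap-lemma} show that $S$ is $C^1$ on the closed quadrant, with zero gradient at the origin. We set
\begin{equation*}
\cR(a,b,c)=S_2(a,b)+S_1(b,c),
\end{equation*}
and we record four properties.

\medskip
\noindent{\bf (P1)} $\cR(a,b,c)=\cR(c,b,a)$ and $\cR(b,b,b)=W'(b)$. For $b>0$, $\cR$ is strictly decreasing in $a$ and in $c$.

\medskip
\noindent{\bf (P2)} $\cR(a,0,c)<0$ unless $a=c=0$.

\medskip
\noindent{\bf (P3)} We have
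\begin{equation*}
S(a,b)=\frac12W(a)+\frac12W(b)+R(a,b),\qquad
R(a,b)=-\frac12\int_a^b\!\!\int_a^bS_{12}\ge0,
\end{equation*}
and $R(a,b)$ increases when the interval between $a$ and $b$ is enlarged.

\medskip
\noindent{\bf (P4)} $S(a\wedge a',b\wedge b')+S(a\vee a',b\vee b')\le S(a,b)+S(a',b')$, where $\wedge$ and $\vee$ denote minimum and maximum.

\medskip
Given positive numbers $a_i$, we join the minimizing laps from $-a_i$ to $a_{i+1}$, changing the sign of every second lap. The resulting function is $C^2$, and its extrema are $\pm(-1)^ia_i$. By Lemma \ref{twist-lemma} it is $C^3$, and hence solves (\ref{ode}), exactly when
\begin{equation}\label{recurrence}
\cR(a_{i-1},a_i,a_{i+1})=0 .
\end{equation}
We call the $a_i$ its {\it amplitudes}. By {\bf (P1)}, two consecutive terms determine a positive solution of (\ref{recurrence}). If $a_{i-1}=a_{i+1}$, the solution $u$ is even about an extremum, and if $a_i=a_{i+1}$, it is odd about a zero.

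A nonconstant, nondecreasing positive solution of (\ref{recurrence}) on $\Z$ is strictly increasing. Indeed, if $a_i=a_{i+1}=b$, then
\begin{equation*}
0=\cR(a_{i-1},b,b)\ge W'(b)\ge\cR(b,b,a_{i+2})=0,
\end{equation*}
which forces $a_{i-1}=b=a_{i+2}$.

We now describe the solutions that tend to zero as $x\to-\infty$. The linearization of (\ref{ode}) at $0$ has eigenvalues $\pm\alpha\pm i\omega$, where $\alpha,\omega>0$, $\omega^2-\alpha^2=1$ and $2\alpha\omega=\sqrt\mu$. We put $\Lambda=e^{\pi\alpha/\omega}$.

\begin{lemma}\label{X-lemma}
There is a positive real analytic function $X(t)=X(t;\mu,\nu)$, defined on an open subset of $\R\times\Omega$, with the following properties.
\begin{enumerate}[(i)]
\item For some $t_0$, locally uniform in $(\mu,\nu)$, $X$ is defined and strictly increasing on $(-\infty,t_0]$. As $t\to-\infty$, $X(t)\to0$ and $X(t+1)/X(t)\to\Lambda$.
\item The positive sequences $(a_i)_{i\le0}$ that solve (\ref{recurrence}) for $i<0$ and tend to $0$ are exactly the sequences $a_i=X(t+i)$, with $t$ in the domain of $X$.
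\end{enumerate}
\end{lemma}

\begin{proof}
The local unstable manifold of $0$ is an odd analytic graph over the $(u,u')$-plane. It depends analytically on the parameters and lies in $\{H=0\}$. The flow on it is a planar focus, so its nonzero orbits consist of laps with extrema of alternating sign. Half a turn takes $(a,0)$ to $(-\tau(a),0)$, and polar coordinates show that $\tau$ is analytic at $a=0$, with $\tau'(0)=\Lambda>1$. By Koenigs' linearization theorem there is a unique analytic function $\phi(s)=s+O(s^2)$ with $\tau(\phi(s))=\phi(\Lambda s)$, and it depends analytically on the parameters. We set $X(t)=\phi(\Lambda^t)$ for sufficiently negative $t$, and we continue $X$ by (\ref{recurrence}) for as long as the next positive term exists. By the implicit function theorem the domain is open and $X$ is analytic.

If $a_i\to0$, then by Lemma \ref{lap-lemma} the associated solution is defined on a half-line and tends to $0$ with three derivatives. It therefore enters the local unstable manifold, and this gives (ii).
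\end{proof}

We will use the following consequence several times.

\medskip
\noindent{\bf (P5)} Suppose $(t_k,\mu_k,\nu_k)\to(t,\mu,\nu)\in\R\times\Omega$, and the sequences $X(t_k+i;\mu_k,\nu_k)$, $i\le0$, are defined, nondecreasing and uniformly bounded. Then $X(t;\mu,\nu)$ is defined.

\medskip
To see this, note that the terms with very negative $i$ converge by (i), and the remaining terms are bounded above and away from zero. We may thus pass to the limit in (\ref{recurrence}).

\section{The Maxwell Point}\label{maxwell-section}

We set $A=a^2$ and $w(A)=W(a)/a^2$. The substitution $u=ay$, $\rho=a^{3/2}\sigma$ gives
\begin{equation}\label{w-formula}
\begin{aligned}
w(A)&=\min_\sigma\int_{-1}^1\Big(\frac29\sigma_y^2-\sigma^{2/3}+g\,\sigma^{-2/3}\Big)dy,\\
g&=y^2\Big[\frac16\Big(Ay^2-\frac{3\nu}{4}\Big)^2+\gamma\Big].
\end{aligned}
\end{equation}

\begin{lemma}\label{convex-lemma}
For $(\mu,\nu)\in\Omega$ we have $w''>0$ on $(0,\infty)$, $w'<0$ on $(0,3\nu/4]$, and $\partial_\mu w>0>\partial_\nu w$. Moreover, $w\to\infty$ as $A\to\infty$, locally uniformly on $\overline\Omega$, and $\inf_Aw>0$ if $(\mu,\nu)\in\overline\Omega$ and $\mu$ is large.
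\end{lemma}

\begin{proof}
The terms $\sigma_y^2$, $-\sigma^{2/3}$ and $\gamma y^2\sigma^{-2/3}$ are convex in $\sigma$. The remaining term is $\frac16y^2z^2\sigma^{-2/3}$, where $z=Ay^2-3\nu/4$ is affine in $A$. Along a line segment with direction $(\dot z,\dot\sigma)$, the second derivative of $z^2\sigma^{-2/3}$ is
\begin{equation*}
\sigma^{-2/3}\Big[\frac25\dot z^2+\frac{10}{9}\Big(\frac{z\dot\sigma}{\sigma}-\frac65\dot z\Big)^2\Big].
\end{equation*}
We apply this to the segment joining the minimizers for two values $A_0,A_1$. These minimizers are bounded, so the second derivative of the integrand in (\ref{w-formula}) is at least $cy^6(A_1-A_0)^2$, with $c>0$ locally uniform. Thus $w$ is locally strongly convex, and $w''>0$.

Since $w$ is differentiable, its derivatives in $A$, $\mu$ and $\nu$ are obtained by differentiating $g$ with the minimizer held fixed. This gives the stated signs.

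Finally, if $M=\max\sigma$, then
\begin{equation*}
w\ge\frac49M^2-2M^{2/3}+M^{-2/3}\int_{-1}^1g\,dy,\qquad
\int_{-1}^1g\,dy=\frac{1+\mu}{3}-\frac{\nu A}{10}+\frac{A^2}{21}.
\end{equation*}
The infimum of this lower bound over $M>0$ tends to infinity with $\int g$. We have $\int g\to\infty$ as $A\to\infty$, and $\int g\ge\frac{4}{75}(1+\mu)$ on $\overline\Omega$.
\end{proof}

In particular, $W'(a)=2a(w+Aw')$ is positive for large $a$, locally uniformly on $\Omega$.

\begin{proof}[Proof of Lemma \ref{maxwell}]
Let $m(\mu,\nu)=\min_Aw$. On $\Omega$ the minimum is attained at a single point $A>3\nu/4$, where $w''>0$. So $m$ is analytic on $\Omega$, with $\partial_\mu m>0>\partial_\nu m$, and it extends continuously to the boundary curve $\gamma=0$, $\mu>0$.

The energy of a lap can be written as
\begin{equation*}
\int_0^T\Big(\frac12(u''+u)^2+\frac\mu2u^2-\frac\nu4u^4+\frac16u^6\Big)dx,
\end{equation*}
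so $m>0$ if $\mu\ge\frac3{16}\nu^2$. The lap $-a\cos x$ has energy $\pi(\frac\mu4a^2-\frac{3\nu}{32}a^4+\frac5{96}a^6)$, so $m<0$ if $\mu<\frac{27}{160}\nu^2$.

The curve $\gamma=0$ is given by $\nu=\bar\nu(\mu):=4\sqrt{(1+\mu)/3}$. Let $\mu_*$ be the least $\mu$ with $m(\mu,\bar\nu(\mu))\ge0$. It is finite by Lemma \ref{convex-lemma}, and $\mu_*\ge9$ by the preceding paragraph. For $0<\mu<\mu_*$, there is exactly one $\nu\in(0,\bar\nu(\mu))$ with $m=0$, and it is an analytic function of $\mu$ with positive derivative. It tends to $0$ as $\mu\to0$. Since $m$ is strictly decreasing in $\nu$, it tends to $\nu_*:=\bar\nu(\mu_*)\ge\sqrt{160/3}>7.3$ as $\mu\to\mu_*$. We take $\mu_M$ to be the inverse function.
\end{proof}

This construction gives three further facts about the curve $\mu=\mu_M(\nu)$, which lies in $\Omega$. The amplitude $a_M$ is analytic in $\nu$ and stays bounded as $\nu\to\nu_*$. We have
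\begin{equation}\label{endpoint}
a_M>u_+:=\sqrt{3\nu/4},\qquad\text{and}\qquad\gamma\to0\ \text{ as }\nu\to\nu_* .
\end{equation}
Lastly, $W''(a_M)=4a_M^4w''(a_M^2)>0$. The linearization of (\ref{recurrence}) at the constant solution $a_M$ is
\begin{equation*}
\xi_{i+1}+\xi_{i-1}=\Big(2+\frac{W''(a_M)}{|S_{12}(a_M,a_M)|}\Big)\xi_i ,
\end{equation*}
so this solution is hyperbolic, with positive multipliers.

\section{Proof of Theorem \ref{stable-theorem}}\label{proof-stable}

The degenerate situation that we need to exclude is the following.

\medskip
\noindent{\bf (M)} $X(t)$ is defined for all $t\in\R$, and each sequence $(X(t+i))_{i\in\Z}$ is nondecreasing and bounded.

\medskip
We define $\cN$ as the set of $\nu\in(0,\nu_*)$ for which {\bf (M)} holds at $\mu=\mu_M(\nu)$.

For a nonnegative sequence $\ba=(a_i)_{i\in\Z}$, we set
\begin{equation*}
\cA(\ba)=\sum_{i\in\Z}\big(W(a_i)+R(a_i,a_{i+1})\big).
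\end{equation*}
For square summable sequences this equals $\sum S(a_i,a_{i+1})$, and its derivative in $a_i$ is $\cR(a_{i-1},a_i,a_{i+1})$. By {\bf (P2)}, a nonzero sequence that minimizes $\cA$ cannot have zero entries, provided we are allowed to increase them. Given $\bar a>0$, we put
\begin{equation*}
\cK_n=\{\ba:\ a_i\ge\bar a\text{ for }1\le i\le n,\quad 0\le a_i\le\bar a\text{ otherwise}\}.
\end{equation*}

\subsection{The Dichotomy}

\begin{claim}\label{dichotomy}
For each $\nu\in(0,\nu_*)$, exactly one of the following holds.
\begin{enumerate}[(a)]
\item $\nu\in\cN$, and at $\mu=\mu_M(\nu)$ we have $X(t+i)\to a_M$ as $i\to\infty$, for every $t$.
\item $\nu\notin\cN$, and there exist $\bar a,\delta,n_0$ such that, for $|\mu-\mu_M(\nu)|<\delta$ and $n\ge n_0$, $\cA$ attains its minimum on $\cK_n$. Every minimizer is a positive, square summable solution of (\ref{recurrence}) with $a_i\ne\bar a$ for all $i$.
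\end{enumerate}
\end{claim}

\begin{proof}
We first take $\mu=\mu_M(\nu)$, so that all terms of $\cA$ are nonnegative. We call $\ba$ a {\it transition} if $a_i\to0$ as $i\to-\infty$ and $a_i\to a_M$ as $i\to+\infty$. Let $c$ be the infimum of $\cA$ over all transitions. For $0<a<a_M$, let $P(a)\ge c$ be the infimum over transitions with $a_0=a$.

Both infima can be approached by nondecreasing transitions that are eventually constant at each end. Indeed, by continuity of $S$ we can make the ends constant at arbitrarily small cost. For $i>0$ we then keep only the entries that exceed all earlier entries with index $\ge0$, and from the first such entry that is at least $a_M$ we continue with the constant $a_M$. For $i<0$ we likewise keep only the successive record minima. By {\bf (P3)} these operations do not increase $\cA$. (For $c$, we first shift the sequence so that $a_0<a_M$.)

\medskip
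\noindent{\it Case 1: $P(a)=c$ for all $a\in(0,a_M)$.} Fix $a$, and take a pointwise limit of nondecreasing transitions with $a_0=a$ whose actions tend to $c$. By Fatou's lemma the limit has $\cA\le c$. Its limits at $\pm\infty$ are zeros of $W$, so it is a minimizing transition. It is therefore positive and solves (\ref{recurrence}). By Lemma \ref{X-lemma} it has the form $X(t+i)$. If $a<X(t_0-1)$, monotonicity forces $t<t_0-1$, so $t$ is the unique point of $(-\infty,t_0]$ with $X(t)=a$. As $a$ varies we obtain all sufficiently negative $t$, and (a) follows.

\medskip
\noindent{\it Case 2: $P(\bar a)>c$ for some $\bar a\in(0,a_M)$.} We now let $\mu$ vary near $\mu_M$ and indicate the dependence on $\mu$ by a subscript. By Lemma \ref{convex-lemma}, $W_\mu(a)\ge\kappa a^2$ on $[0,\bar a]$ for a fixed $\kappa>0$. Also, $W_\mu$ has a unique minimum point $a_\mu$ on $[\bar a,\infty)$, and $a_\mu\to a_M$ as $\mu\to\mu_M$. On $\cK_n$, the functional
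\begin{equation}\label{renormalized}
\tilde\cA_\mu(\ba)=\cA_\mu(\ba)-nW_\mu(a_\mu)
\end{equation}
is a sum of nonnegative terms, once $W_\mu(a_\mu)$ is subtracted from each of $W_\mu(a_1),\dots,W_\mu(a_n)$. Its minimum is attained by Fatou's lemma, and minimizers are square summable.

For an upper bound, take a nondecreasing, eventually constant transition $\mathbf{y}$ with $\cA(\mathbf{y})<c+\epsilon$, shifted so that $y_0\le\bar a\le y_1$. Replace its final value by $a_\mu$, and use the trial sequence $a_i=y_{\min(i,n+1-i)}$. This shows that
\begin{equation}\label{upper}
\limsup_{\mu\to\mu_M,\ n\to\infty}\ \min_{\cK_n}\tilde\cA_\mu\le2c .
\end{equation}

Suppose there are minimizers $\ba^k$, for $\mu_k\to\mu_M$ and $n_k\to\infty$, with $a^k_{i_k}=\bar a$. By reflection we may assume $i_k\le(n_k+1)/2$. Along a subsequence, $a^k_i\to y_i$ and $a^k_{n_k+1-i}\to z_i$ for each $i$. Fatou's lemma and (\ref{upper}) give $\cA(\mathbf{y})+\cA(\mathbf{z})\le2c$. Together with the constraints, this shows that $\mathbf{y}$ and $\mathbf{z}$ are transitions, so each has action at least $c$. If $i_k$ has a bounded subsequence, then $\cA(\mathbf{y})\ge P(\bar a)>c$, a contradiction. Otherwise the term with index $i_k$ is counted in neither limit and contributes a further $W(\bar a)>0$, again contradicting (\ref{upper}).

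Hence, for $\mu$ near $\mu_M$ and $n$ large, no minimizer takes the value $\bar a$. Minimizers are then positive and solve (\ref{recurrence}). They tend to $0$ at both ends, so {\bf (M)} fails by Lemma \ref{X-lemma}(ii). This proves (b).
\end{proof}

\subsection{The Exceptional Set}

\begin{claim}\label{discrete}
The set $\cN$ has no accumulation point in $(0,\nu_*]$.
\end{claim}

\begin{proof}
Throughout this proof $\mu=\mu_M(\nu)$.

\medskip
\noindent{\it The endpoint.} Suppose $\nu_k\in\cN$ and $\nu_k\to\nu_*$. By Claim \ref{dichotomy}(a), the continuous function $X$ takes every value in $(0,a_M)$. By (\ref{endpoint}), there is thus a solution $u_k$ of (\ref{ode}), with $H=0$ and amplitudes below $a_M$, that has a local maximum $u_k(0)=u_+$.

We apply Lemma \ref{lap-lemma}, which is uniform up to $\gamma=0$, to the two laps adjacent to $x=0$. A subsequence converges in $C^3$ on these laps to a nonconstant solution $u$ for the limiting parameters. This solution has a local maximum $u(0)=u_+$. By (\ref{G-square}), the limiting potential satisfies $G(u_+)=G'(u_+)=0$. Then $H=0$ gives $u''(0)=0$, and since $0$ is a local maximum, $u'''(0)=0$. So $u$ has the same initial data as the equilibrium $u_+$, which is a contradiction.

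\medskip
\noindent{\it Interior points.} Suppose that distinct points $\nu_k\in\cN$ converge to $\nu_0\in(0,\nu_*)$. We show that $\cN$ contains a neighborhood of $\nu_0$. The amplitudes for $\nu_k$ are bounded by $a_M(\nu_k)$, so {\bf (P5)} gives $\nu_0\in\cN$. Thus Claim \ref{dichotomy}(a) holds at $\nu_0$, and the sequences $X(t+i;\nu_0)$ increase strictly to $a_M(\nu_0)$.

We apply the analytic stable manifold theorem with parameters to the hyperbolic constant solution $a_M$. It gives $r>0$ and an analytic function $\Psi(b,\nu)$, defined for $\nu$ near $\nu_0$ and $|b-a_M(\nu)|<r$, with two properties. A solution of (\ref{recurrence}) that stays within $r$ of $a_M$ for $i\ge N$ satisfies $a_{N+1}=\Psi(a_N,\nu)$. Conversely, the iterates of $\Psi(\cdot,\nu)$ solve (\ref{recurrence}) and converge monotonically to $a_M$.

By Dini's theorem there is an $N$ with $X(t+N;\nu_0)>a_M(\nu_0)-r/2$ for all $t\in[0,1]$. Let $I$ be a small open interval around $\nu_0$. For $\nu\in I$ and $t\in[0,1]$, the terms $X(t+i;\nu)$, $i\le N+1$, are defined and increasing in $i$, and the last two lie in $(a_M(\nu)-r,a_M(\nu))$. We set
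\begin{equation*}
D(t,\nu)=X(t+N+1;\nu)-\Psi\big(X(t+N;\nu),\nu\big).
\end{equation*}
For $\nu=\nu_k\in I$ the sequence goes on increasing to $a_M(\nu_k)$, so $D(t,\nu_k)=0$. For each $t$ the function $D(t,\cdot)$ is analytic on $I$, and hence it vanishes identically. Thus {\bf (M)} holds for all $\nu\in I$.

\medskip
The set of accumulation points of $\cN$ in $(0,\nu_*)$ is therefore open as well as closed. It omits a neighborhood of $\nu_*$, so it is empty.
\end{proof}

\subsection{The Morse Index}

We fix $\nu\notin\cN$, and take $\mu$ and $n$ as in Claim \ref{dichotomy}(b). The set of minimizers of $\cA$ on $\cK_n$ is compact under pointwise convergence, so there is a minimizer with the largest possible entry $a_1$. By {\bf (P4)}, the pointwise maximum of this minimizer and its reflection under $i\mapsto n+1-i$ is again a minimizer. We denote it by $\ba$. It is symmetric, and its entry $a_1$ is still the largest possible.

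Let $u$ be the associated solution of (\ref{ode}). It decays exponentially at both ends, $E(u)=\cA(\ba)$, and after a translation it has the parity stated in Theorem \ref{stable-theorem}. It remains to prove the following.

\begin{claim}
The pulse $u$ is stable.
\end{claim}

\begin{proof}
All critical points of $u$ are nondegenerate. If $\varphi\in C_c^\infty(\R)$ and $\epsilon$ is small, then $u+\epsilon\varphi$ also consists of laps, up to alternating signs, and its amplitude sequence $\mathbf{b}$ lies in $\cK_n$. By the definition of $S$,
\begin{equation*}
E(u+\epsilon\varphi)\ge\cA(\mathbf{b})\ge\cA(\ba)=E(u).
\end{equation*}
Thus $\langle\mathcal{L}\varphi,\varphi\rangle\ge0$, and $\mor(\mathcal{L})=0$.

We translate $u$, and change its sign if necessary, so that $u(0)=a_1$ and $u'(0)=0$. Let $Y=\{\varphi\in H^2(\R):\varphi(0)=\varphi'(0)=0\}$. Suppose the quadratic form of $\mathcal{L}$ vanishes at some $\varphi\in Y$. The restrictions of $\varphi$ to the two half-lines, extended by zero, lie in $H^2$, and the form vanishes on each. Since $\mathcal{L}\ge0$, they belong to $\ker\mathcal{L}$. They vanish on a half-line, so they are zero. The form is a compact perturbation of a coercive form, and we conclude that it is coercive on $Y$.

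By the analytic implicit function theorem, for $a$ near $a_1$ there is a unique $v_a$ near $u$ in $H^2$ such that $v_a(0)=a$, $v_a'(0)=0$, and $v_a$ is a critical point of $E$ on $v_a+Y$. The map $a\mapsto v_a$ is analytic, $v_{a_1}=u$, and
\begin{equation}\label{fiber}
E(v)\ge E(v_a)+c\|v-v_a\|_{H^2}^2\quad\text{for }v\in v_a+Y\text{ near }u .
\end{equation}

On each half-line, $v_a$ solves (\ref{ode}), decays, and is uniformly $C^3$-close to $u$. On a compact set the nondegenerate extrema of $u$ persist. Outside it, $v_a$ lies in the local stable or unstable manifold of $0$. So $v_a$ consists of laps, and its amplitude sequence $\mathbf{b}$ lies in $\cK_n$, with $b_1=a$. Therefore
\begin{equation*}
e(a):=E(v_a)\ge\cA(\mathbf{b})\ge\cA(\ba)=e(a_1).
\end{equation*}
The analytic function $e$ is not constant, since otherwise $\mathbf{b}$ would be a minimizer with $b_1>a_1$ for some $a$. Consequently $e(a)-e(a_1)\ge c|a-a_1|^{2k}$ near $a_1$, for some $k\ge1$.

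Finally, let $d(v,u)$ be small. Since $u'$ changes sign at $0$ and $H^2(\R)$ embeds in $C^1$, we can translate $v$ so that it is close to $u$ and $v'(0)=0$. With $a=v(0)$, inequality (\ref{fiber}) gives
\begin{equation*}
E(v)-E(u)\ge c\|v-v_a\|^2_{H^2}+c|a-a_1|^{2k}\ge c'\|v-u\|_{H^2}^{2k},
\end{equation*}
which implies (\ref{coercive}).
\end{proof}

Together with Claim \ref{discrete}, this completes the proof of Theorem \ref{stable-theorem}. \hfill$\square$

\section{Proof of Theorem \ref{snake-theorem}}\label{proof-snake}

We fix $\nu\in(0,4/\sqrt3]\setminus\cN$, so that $(\mu,\nu)\in\Omega$ for every $\mu>0$. We will find the curves in the $(t,\mu)$-plane. Their oscillation will come from the next claim.

\begin{claim}\label{never-M}
Property {\bf (M)} fails for every $\mu>0$.
\end{claim}

\begin{proof}
Suppose {\bf (M)} holds. Each sequence $X(t+i)$ converges to a positive zero of $W'$. Hence $\hat a=\sup X$ is finite and $W'(\hat a)=0$.

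Suppose first that $W>0$ on $(0,\hat a]$. Choose $a>\hat a$ with $W>0$ on $(0,a]$, and minimize $\sum_{i<0}S(y_i,y_{i+1})$ over sequences with $y_0=a$ and $0\le y_i\le a$. The terms are nonnegative by {\bf (P3)}, so a minimizer exists and tends to $0$. It is positive by {\bf (P2)}. If $y_i=a$ for some $i<0$, discarding the later entries would lower the sum. So $\mathbf{y}$ solves (\ref{recurrence}) for $i<0$, and Lemma \ref{X-lemma} shows that $X$ takes the value $a$. This is a contradiction.

Suppose next that $W$ is negative somewhere on $(0,\hat a]$. Minimize $\sum_{i=0}^{n-1}S(y_i,y_{i+1})$ subject to $y_0=y_n=0$ and $0\le y_i\le\hat a$. For large $n$ the minimum is negative, so the minimizer is not zero, and
\begin{equation}\label{subsolution}
\cR(y_{i-1},y_i,y_{i+1})\le0\quad\text{whenever }y_i>0 .
\end{equation}
At a first index with $y_i=\hat a$, {\bf (P1)} would give $\cR>W'(\hat a)=0$. So $\max y_i<\hat a$, and for some $t$ we have $X(t+i)>y_i$ for $0\le i\le n$. We decrease $t$ until equality first occurs at some index, and we let $i$ be the smallest such index. Then $y_i>0$ and $y_{i-1}<X(t+i-1)$. By {\bf (P1)} and (\ref{recurrence}), this contradicts (\ref{subsolution}).

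Thus $W\ge0$ on $[0,\hat a]$, and $W(b)=0$ for some $b\in(0,\hat a]$. Necessarily $W'(b)=0$, so $w=w'=0$ at $b^2$. By convexity $m(\mu,\nu)=0$, which means that $\mu=\mu_M(\nu)$. But $\nu\notin\cN$.
\end{proof}

On the domain of $X$ we define the analytic functions
\begin{equation*}
p(t)=\cR\big(X(t-1),X(t),X(t-1)\big),\qquad
q(t)=\cR\big(X(t-1),X(t),X(t)\big).
\end{equation*}
When $X(t+1)$ is defined, $p(t)$ has the sign of $X(t+1)-X(t-1)$, and $q(t)$ has the sign of $X(t+1)-X(t)$. A zero of $p$ gives an even pulse, and a zero of $q$ gives an odd pulse. By {\bf (P1)},
\begin{equation}\label{pq-bound}
p(t),\ q(t)\ge W'(X(t))\quad\text{if }X(t-1)\le X(t).
\end{equation}

\begin{claim}\label{small-mu}
There exist $\mu_1\in(0,\nu^2/4)$ and $C>0$ such that, for $0<\mu\le\mu_1$ and every $t$, we have $q(t+i)<0$ for some integer $i$. Up to the first such $i$, the amplitudes $X(t+i)$ are at most $C\sqrt\mu$.
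\end{claim}

\begin{proof}
We put $\theta=\log(b/a)$ and $A=ab$. Rescaling $u$ by $\sqrt A$, we have $S(a,b)=A\,\Sigma(\theta,A,\mu)$, where $\Sigma$ is the least energy of a lap from $-e^{-\theta/2}$ to $e^{\theta/2}$ for the potential $G(\sqrt A\,u)/A$. By Remark \ref{general-G}, $\Sigma$ is analytic near $(0,0,0)$, and it is even in $\theta$. At the origin the minimizing lap is $-\cos x$, so
\begin{equation*}
\Sigma=\kappa\theta^2+c_1\mu-c_2A+O(\theta^4+\mu^2+A^2),\qquad c_1=\frac\pi4,\quad c_2=\frac{3\pi\nu}{32}.
\end{equation*}
Here $\kappa>0$, because $S_{12}(1,1)=-2\kappa$ for the limiting potential $u^2/2$.

Let $a_i=X(t+i)$ and $\theta_i=\log(a_{i+1}/a_i)$. Equation (\ref{recurrence}) becomes $f(\theta_i,a_i^2)+f(-\theta_{i-1},a_i^2)=0$, where
\begin{equation*}
\begin{aligned}
f(\theta,r)&=e^\theta\big(\Sigma_\theta-\Sigma-A\Sigma_A\big)\big|_{A=re^\theta}\\
&=2\kappa\theta+\kappa\theta^2-c_1\mu+2c_2r+O\big(|\theta|^3+|\theta|(r+\mu)+r^2+\mu^2\big).
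\end{aligned}
\end{equation*}
Set $k_1=c_1/\kappa$ and $k_2=2c_2/\kappa$. When $\theta_{i-1}$, $a_i$ and $\mu$ are small, the implicit function theorem shows that $a_{i+1}$ exists and that
\begin{equation}\label{theta-inequality}
\theta_i\le\theta_{i-1}-\frac12\theta_{i-1}^2+2k_1\mu-\frac12k_2a_i^2 .
\end{equation}
As $i\to-\infty$, we have $\theta_i\to\log\Lambda\le\frac\pi2\sqrt\mu$. Fix $K>\pi/2$ with $K^2\ge4k_1$. By (\ref{theta-inequality}), the bound $\theta_i\le K\sqrt\mu$ persists as long as the $\theta_i$ are nonnegative and the $a_i$ are small.

If $a_i^2$ reaches $8k_1\mu/k_2$, then from that point on $\theta_i$ drops by at least $2k_1\mu$ at each step. It becomes negative within $O(\mu^{-1/2})$ steps, during which $a_i$ grows by a bounded factor. This gives the claim in that case.

The only remaining possibility is that $a_i$ increases forever, to a limit $b=O(\sqrt\mu)$ with $W'(b)=0$. Since $w'$ is close to $-c_2$ there, we have $W''(b)=4b^2(2w'+b^2w'')<0$. The differences $d_i=b-a_i>0$ satisfy $\alpha_id_{i+1}+\beta_id_{i-1}=\gamma_id_i$, where $\alpha_i,\beta_i\to|S_{12}(b,b)|$ and $\gamma_i\to2|S_{12}(b,b)|+W''(b)$. So $d_{i+1}+d_{i-1}\le2d_i$ for large $i$. A positive concave sequence on a half-line cannot tend to $0$, and this possibility is excluded.
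\end{proof}

We take $\zeta=p$ for even pulses and $\zeta=q$ for odd pulses. Let $\cU\subset\R\times(0,\infty)$ be the open set of points $(t,\mu)$ at which
\begin{equation}\label{U-defined}
\zeta(t)<0,\qquad\text{or}\qquad q(t-l)<0\ \text{ for some integer }l\ge1 .
\end{equation}
In each alternative, only the quantity concerned is required to be defined. We let $Z$ be the boundary of $\cU$ in $\R\times(0,\infty)$.

\begin{claim}\label{boundary}
If $(t,\mu)\in Z$, then $\zeta(t)=0$ and $q(t-l)>0$ for all $l\ge1$. The set $Z$ is a locally finite graph.
\end{claim}

\begin{proof}
Take $(t_k,\mu_k)\in\cU$ converging to $(t,\mu)$. Let $j\ge0$ be the largest shift at which one of the inequalities in (\ref{U-defined}) holds, where $j=0$ refers to $\zeta$. By Lemma \ref{X-lemma}(i) this number is bounded, and we may assume that it is independent of $k$. The amplitudes are nondecreasing up to $X(t_k-j)$. By (\ref{pq-bound}), $W'(X(t_k-j))<0$, so they are uniformly bounded. By {\bf (P5)}, $X(t-j)$ is defined at the limit. Since $(t,\mu)\notin\cU$, we have $q(t-j)=0$ if $j\ge1$, and $\zeta(t)=0$ if $j=0$.

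Suppose $q(t-l)=0$ for some $l\ge1$, and take the largest such $l$. Then the sequence is symmetric, and
\begin{equation*}
X(t-l+2)=X(t-l-1)<X(t-l)=X(t-l+1).
\end{equation*}
Both $p$ and $q$ are therefore negative at $t-l+1$, which puts $(t,\mu)$ in $\cU$. This contradiction proves the first assertion.

It follows that $\cU$ coincides with $\{\zeta<0\}$ near each point of $Z$. So $Z$ is a closed semianalytic set of dimension at most one, and such a set is a locally finite graph \cite{BM}.
\end{proof}

Each point of $Z$ thus gives a pulse of the required parity, whose amplitudes increase up to its center. We center the pulse at $x=0$ and choose its sign continuously. It then depends continuously on $(t,\mu)$ in $H^2(\R)$, since the exponential decay is locally uniform. We now examine the sides of a rectangle $[-T,T]\times[\mu',\nu^2/4]$, where $0<\mu'<\mu_1$ and $T$ is large.

\medskip
\noindent{\it The side $\mu=\nu^2/4$.} A pulse or periodic solution of (\ref{ode}) satisfies
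\begin{equation*}
\int\big((u''+u)^2+\mu u^2-\nu u^4+u^6\big)dx=0,
\end{equation*}
which is impossible for $\mu\ge\nu^2/4$. For these $\mu$ there are no pulses, and $W'$ has no positive zero, so $W'>0$. By (\ref{pq-bound}) and Claim \ref{boundary}, $\overline\cU$ does not meet $\{\mu\ge\nu^2/4\}$.

\medskip
\noindent{\it The side $t=-T$.} By Lemma \ref{X-lemma}(i), this side does not meet $\overline\cU$ when $T$ is large.

\medskip
\noindent{\it The opposite corner.} By Claim \ref{small-mu} and the compactness of $[0,1]\times[\mu',\mu_1]$, we have $[T,\infty)\times[\mu',\mu_1]\subset\cU$ when $T$ is large.

\medskip
Within the rectangle, $Z$ therefore separates the corner $(T,\mu')$ from the two sides just described. A compact set that separates two boundary arcs of a disk contains a continuum meeting both of the remaining arcs. So $Z$ contains a continuum that joins the side $\mu=\mu'$ to a point on the side $t=T$ with $\mu>\mu_1$.

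The set $Z\cap\{\mu=\mu_1\}$ is compact and semianalytic, so it has finitely many components. Letting $\mu'\to0$ and $T\to\infty$, we find a single component $Z_0$ of $Z$ for which both $Z_0\cap\{\mu\le\mu_1\}$ and $Z_0\cap\{\mu\ge\mu_1\}$ are noncompact. Each of these is a locally finite graph with finitely many components, so each contains a path that leaves every compact set. Along the first path $\mu\to0$, and along the second $t\to+\infty$. Joining them within $Z_0$, we obtain a curve $(t(s),\mu(s))$, $s\in\R$, and corresponding pulses $u_s$.

Claim \ref{small-mu} gives (i). For large $s$ we have $\mu_1\le\mu(s)<\nu^2/4$, and the amplitudes are uniformly bounded by (\ref{pq-bound}). The number of amplitudes above a fixed positive level tends to infinity with $t(s)$. By Lemma \ref{lap-lemma}, each of the corresponding laps has $L^2$ norm bounded below, and (ii) follows.

Finally, suppose $\mu(s)\to\mu_\infty$ as $s\to+\infty$. Given any $t\in\R$, there are $s_k\to\infty$ with $t(s_k)=t+k$ for all large integers $k$. The sequences $X(t+i;\mu(s_k))$, $i\le k$, are increasing and uniformly bounded. By {\bf (P5)}, property {\bf (M)} holds at $\mu_\infty$. This contradicts Claim \ref{never-M} and proves (iii). \hfill$\square$

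\section{Application to Pinned Fronts}\label{application}

In a gradient flow, one expects a front to move toward the state of higher energy. Pomeau \cite{Pomeau} argued that a front adjoining a periodic pattern should instead remain at rest over an interval of parameters. Our construction confirms this for (\ref{sh}).

\begin{corollary}
Let $\nu\in(0,\nu_*)\setminus\cN$. For every $\mu$ in a neighborhood of $\mu_M(\nu)$, equation (\ref{sh}) has a steady state that tends to $0$ as $x\to-\infty$ and to a nonconstant periodic steady state as $x\to+\infty$. Its linearization satisfies $\mathcal{L}\ge0$. The energy per period of the periodic state has the sign of $\mu-\mu_M(\nu)$.
\end{corollary}

\begin{proof}
We fix $\mu$ and let $n\to\infty$ in Claim \ref{dichotomy}(b). The trial sequences used for (\ref{upper}) show that the minimum of (\ref{renormalized}) stays bounded. A subsequence of the minimizers therefore converges pointwise to a solution $\ba$ of (\ref{recurrence}), which is positive by {\bf (P2)}. By Fatou's lemma, $a_i\to0$ as $i\to-\infty$ and $a_i\to a_\mu$ as $i\to+\infty$.

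For $\mu$ near $\mu_M$ we have $W_\mu''(a_\mu)>0$. The constant solution $a_\mu$ is then hyperbolic, so the amplitudes and the lap lengths converge exponentially. Hence the associated solution of (\ref{ode}) approaches a translate of the periodic solution with amplitude $a_\mu$. It is a locally uniform limit of translates of stable pulses, so $\mathcal{L}\ge0$. The energy per period is $2W_\mu(a_\mu)$, and this has the sign of $m(\mu,\nu)$, which is the sign of $\mu-\mu_M(\nu)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} S. Aubry and P. Y. Le Daeron, {\it The discrete Frenkel--Kontorova model and its extensions I}, Physica D {\bf 8} (1983) 381--422.

\bibitem{BCJLMS} M. Beck, G. Cox, C. Jones, Y. Latushkin, K. McQuighan, and A. Sukhtayev, {\it Instability of pulses in gradient reaction-diffusion systems: a symplectic approach}, Phil. Trans. R. Soc. A {\bf 376} (2018) 20170187.

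\bibitem{BJP} M. Beck, J. Jaquette, and H. Pieper, {\it The Maslov index, degenerate crossings and the stability of pulse solutions to the Swift--Hohenberg equation}, preprint, 2024.

\bibitem{BKLSW} M. Beck, J. Knobloch, D. J. B. Lloyd, B. Sandstede, and T. Wagenknecht, {\it Snakes, ladders, and isolas of localized patterns}, SIAM J. Math. Anal. {\bf 41} (2009) 936--972.

\bibitem{BV} J. B. van den Berg and R. C. Vandervorst, {\it Second order Lagrangian twist systems: simple closed characteristics}, Trans. Amer. Math. Soc. {\bf 354} (2002) 1393--1420.

\bibitem{BM} E. Bierstone and P. D. Milman, {\it Semianalytic and subanalytic sets}, Publ. Math. IH\'ES {\bf 67} (1988) 5--42.

\bibitem{BS} J. J. Bramburger and B. Sandstede, {\it Spatially localized structures in lattice dynamical systems}, J. Nonlinear Sci. {\bf 30} (2020) 603--644.

\bibitem{BK} J. Burke and E. Knobloch, {\it Snakes and ladders: localized states in the Swift--Hohenberg equation}, Phys. Lett. A {\bf 360} (2007) 681--688.

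\bibitem{CK} S. J. Chapman and G. Kozyreff, {\it Exponential asymptotics of localised patterns and snaking bifurcation diagrams}, Physica D {\bf 238} (2009) 319--354.

\bibitem{CDB} F. Chardard, F. Dias, and T. J. Bridges, {\it Computing the Maslov index of solitary waves, Part 1: Hamiltonian systems on a four-dimensional phase space}, Physica D {\bf 238} (2009) 1841--1867.

\bibitem{CRT} P. Coullet, C. Riera, and C. Tresser, {\it Stable static localized structures in one dimension}, Phys. Rev. Lett. {\bf 84} (2000) 3069--3072.

\bibitem{DMCK} A. D. Dean, P. C. Matthews, S. M. Cox, and J. R. King, {\it Exponential asymptotics of homoclinic snaking}, Nonlinearity {\bf 24} (2011) 3323--3351.

\bibitem{Henry} D. Henry, {\it Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. {\bf 840}, Springer, 1981.

\bibitem{HS} P. Howard and A. Sukhtayev, {\it The Maslov and Morse indices for Sturm--Liouville systems on the half-line}, Discrete Contin. Dyn. Syst. {\bf 40} (2020) 983--1012.

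\bibitem{KKV} W. D. Kalies, J. Kwapisz, and R. C. A. M. VanderVorst, {\it Homotopy classes for stable connections between Hamiltonian saddle-focus equilibria}, Comm. Math. Phys. {\bf 193} (1998) 337--371.

\bibitem{MS} E. Makrides and B. Sandstede, {\it Existence and stability of spatially localized patterns}, J. Differential Equations {\bf 266} (2019) 1073--1120.

\bibitem{Mather} J. N. Mather, {\it A criterion for the non-existence of invariant circles}, Publ. Math. IH\'ES {\bf 63} (1986) 153--204.

\bibitem{Pomeau} Y. Pomeau, {\it Front motion, metastability and subcritical bifurcations in hydrodynamics}, Physica D {\bf 23} (1986) 3--11.

\bibitem{SB} H. Sakaguchi and H. R. Brand, {\it Stable localized solutions of arbitrary length for the quintic Swift--Hohenberg equation}, Physica D {\bf 97} (1996) 274--285.

\bibitem{WC} P. D. Woods and A. R. Champneys, {\it Heteroclinic tangles and homoclinic snaking in the unfolding of a degenerate reversible Hamiltonian--Hopf bifurcation}, Physica D {\bf 129} (1999) 147--170.

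\end{thebibliography}

\end{document}
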